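\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{oquestion}{Open Question}
\newcommand{\LIS}{\mathrm{LIS}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SUM}{\mathsf{SUM}}
\newcommand{\MAX}{\mathsf{MAX}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\loss}{loss}

\title{The Approximation--Time Trade-off for Estimating\\ the Longest Increasing Subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a sequence of length $n$ whose longest increasing subsequence (LIS) has length at least $\lambda n$. Andoni, Nosatzki, Sinha and Stein approximate this length within $1/\lambda^{o(1)}$ in time $n^{o(1)}/\lambda$, against a trivial lower bound of $\Omega(1/\lambda)$.

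We determine the factor between these two bounds. For approximation $\alpha$, we give a non-adaptive algorithm with running time
\[
\frac1\lambda\cdot\exp\left(\frac{\log(1/\lambda)}{\sqrt{\log\alpha}}\cdot(\log\log n)^{O(1)}\right).
\]
We prove a query lower bound, valid for adaptive algorithms, that matches this up to the power of $\log\log n$ whenever $\lambda\ge n^{-0.99}$ and $2\le\alpha\le\lambda^{-c/\log\log(1/\lambda)}$. For approximation $1/\lambda^{o(1)}$, the factor $n^{o(1)}$ can be reduced to $\exp((\log n)^{1/2+o(1)})$, and we show that the exponent $1/2$ is optimal.

The algorithm starts from the random greedy increasing subsequence and improves its choice of pivots by a few rounds of multiplicative updates. The lower bound uses random max/sum formulas in which the right sampling rate must be guessed anew at every level.
\end{abstract}

\section{Introduction}

The longest increasing subsequence of $n$ numbers can be found in time $O(n\log n)$ \cite{Fre75}. Estimating its length, also written $\LIS$, without reading the whole input is one of the oldest problems in sublinear algorithms. It goes back to the sortedness tester of \cite{EKKRV00}.

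The natural parameter is a lower bound $\lambda$ on $\LIS/n$. As in earlier work, an \emph{$\alpha$-approximation} outputs a number that is at most $\LIS$ on every input, and at least $\LIS/\alpha$ whenever $\LIS\ge\lambda n$. Saks and Seshadhri \cite{SS17} achieve additive error $\delta n$ in time $(1/\delta)^{O(1/\delta)}\log^{O(1)}n$. For small $\lambda$, the algorithms of \cite{RSSS19,MS21,NV21} have approximation polynomial in $1/\lambda$, and their query complexity contains a power of $n$ in the worst case.

Andoni, Nosatzki, Sinha and Stein \cite{ANSS22} removed both polynomial losses. Their non-adaptive algorithm gives approximation $1/\lambda^{o(1)}$ in time $n^{o(1)}/\lambda$. Call the ratio of the running time to $1/\lambda$ the \emph{overhead}. Their overhead is $n^{O(\delta\log(1/\delta))}$ for approximation about $\lambda^{-\delta}$, and it is $n^{O((\log\log(1/\lambda))^{-1/3})}$ in their main theorem. They ask whether LIS is essentially as easy to estimate as the weight of a binary vector, where the overhead is constant. We study the quantitative form of this question.

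\begin{center}
\emph{What is the smallest overhead with which LIS can be approximated within a factor $\alpha$?}
\end{center}

\subsection{Our contributions}

Write $L=\ln(1/\lambda)$ and $\ell=\ln\ln n$. We show that the logarithm of the optimal overhead is essentially $L/\sqrt{\ln\alpha}$.

\begin{theorem}[Main theorem]\label{thm:main}
For all $n$, $\lambda\in[1/n,1/2]$ and $\alpha\in[2,1/\lambda]$, there is a randomized non-adaptive algorithm that, with high probability, computes an $\alpha$-approximation of $\LIS$ in time
\[
\frac1\lambda\cdot\exp\left(O\left(\frac{(L+\ell)\,\ell^2}{\sqrt{\ln\alpha}}\right)\right).
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is a constant $c>0$ such that the following holds when $L_*=\ln\min\{1/\lambda,\lambda n\}$ is sufficiently large. Consider any algorithm, possibly adaptive, that computes an $\alpha$-approximation of $\LIS$ with probability $2/3$.
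\begin{enumerate}
\item If $\alpha\le\exp(cL_*/\ln L_*)$, then, with $\beta=\alpha L_*$, its number of queries is at least
\[
\frac1\lambda\cdot\exp\left(\Omega\left(\frac{L_*}{\sqrt{\ln\beta}\,\ln\ln\beta}\right)\right).
\]
\item If $\alpha\le\exp(\delta L_*)$ for a fixed $\delta\in(0,c]$, and $L_*$ is large in terms of $\delta$, then its number of queries is at least $\lambda^{-1}\exp\big(L_*^{1/2-O(\delta)}\big)$.
\end{enumerate}
\end{theorem}

For $\lambda\ge n^{-0.99}$ we have $L_*=\Theta(L)$. If $\alpha$ is then too large for the first part, $L/\sqrt{\ln\alpha}=L^{1/2+o(1)}$. So the two parts together cover all sub-polynomial approximation factors.

\begin{corollary}\label{cor:tight}
Suppose that $\lambda\ge n^{-0.99}$ and that $L$ grows faster than every power of $\ell$. For $2\le\alpha\le1/\lambda^{o(1)}$, both the time complexity and the query complexity of $\alpha$-approximating $\LIS$, with or without adaptivity, are
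\[
\frac1\lambda\cdot\exp\left(\big(L/\sqrt{\ln\alpha}\big)^{1\pm o(1)}\right).
\]
\end{corollary}

Here are three points on this curve. The lower bounds already hold at $\lambda=n^{-1/2}$.
\begin{itemize}
\item Approximation $\lambda^{-\delta}$ has overhead $\exp(O(\ell^2\sqrt{L/\delta}+\ell^3))$. Letting $\delta$ tend to zero slowly, the $n^{o(1)}$ in the main theorem of \cite{ANSS22} becomes $\exp((\ln n)^{1/2+o(1)})$, for every $\lambda=o(1)$. The exponent $1/2$ cannot be lowered.
\item The approximation and the overhead can both be $\exp((\ln n)^{2/3+o(1)})$. The exponent $2/3$ cannot be lowered.
\item A constant-factor approximation needs overhead $n^{1/\ell^{1/2+o(1)}}$.
\end{itemize}

\paragraph{Technical Contributions.} The proofs have three main ingredients.
\begin{itemize}
\item We describe LIS as a \emph{pivot game}, in which uniformly random pivots are within relative entropy about $\ell L$ of a good strategy. Multiplicative updates therefore need only about $\ell L/\ln\alpha$ rounds.
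\item We cut the game into stages and clip its payoffs. Each stage then costs only a polylogarithmic factor in samples.
\item We construct max/sum formulas that are hard for non-adaptive algorithms, and superpose many of them to make adaptivity useless.
\end{itemize}

The powers of $\ell$ matter when $\alpha$ is very small. For $\ln\alpha=O(\ell^4)$, the overhead in Theorem~\ref{thm:main} is at least polynomial in $1/\lambda$. In particular, this paper does not give the $(1+\eps)$-approximation asked for in \cite{ANSS22}. Our lower bound suggests a sharper version of that question.

\begin{oquestion}
Is there a constant-factor approximation with overhead $n^{1/\ell^{1/2-o(1)}}$?
\end{oquestion}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from three lemmas, which are proved in Sections~\ref{sec:round}--\ref{sec:progress}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read independently.

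\subsection{Related work}

Splitting a box at a sampled point is central to \cite{SS17}. Our canonical boxes refine the candidate intervals of \cite{RSSS19,ANSS22}. Combining many cheap estimates with a few expensive ones is the principle of precision sampling \cite{AKO10,AKO11}, on which the Precision Tree of \cite{ANSS22} is built. Our update rule is the classical one of Baum and Eagon \cite{BE67} and Cover \cite{Cov84}. Running a separate learner at each state of a decision process appears in \cite{EKM09}.

Newman and Varma \cite{NV21}, building on \cite{BCLW19}, hide information at random scales to show that additive error $\delta n$ needs $(\log n)^{\Omega(\log(1/\delta))}$ non-adaptive queries. Andoni, Krauthgamer and Onak \cite{AKO10} prove a trade-off for the asymmetric query complexity of edit distance, with a lower bound of $2^{\Omega(\log n/(\log\alpha+\log\log n))}$. We borrow their idea of amplifying hardness by substitution. We analyze substitution by comparison with erasure channels, following \cite{PW20,AB20}.

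The algorithm of \cite{ANSS22} was applied to longest common subsequence in \cite{Nos21}. There are recent approximation schemes for that problem and for edit distance \cite{MR26,Ope26}, with access to the whole input. Our proofs do not use these results.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Boxes and chains.}
We identify the input $y$ with the points $(x,y_x)$, $x\in[n]$. Of two equal values, the later one counts as smaller. A \emph{chain} is the point set of an increasing subsequence.

A \emph{box} $B$ is the product of an interval $I(B)\subseteq[n]$ of positions and an interval of values. It \emph{covers} the positions in $I(B)$. Its \emph{width} is $w(B)=|I(B)|$, its \emph{mass} $m(B)$ is its number of points, and $\LIS(B)$ is the size of its largest chain. A family of boxes is \emph{increasing} if each lies strictly above and to the right of the previous one. The \emph{halves} of $B$ at a point $p\in B$ are the parts of $B$ strictly to the lower left and strictly to the upper right of $p$.

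\paragraph{Pieces.}
A \emph{piece} is a pair $(B,C)$, where $C$ is a nonempty chain in the box $B$. We measure its sparsity by
\[
u(B,C)=\ln\frac{m(B)}{|C|},\qquad v(B,C)=\ln\frac{w(B)}{|C|},\qquad \psi=u+v.
\]
Both $u$ and $v$ lie in $[0,\ln n]$.

\paragraph{Columns and densities.}
A \emph{column} is an integer interval $(a2^h,(a+2)2^h]$ that meets $[n]$, where $0\le h\le\lceil\log_2n\rceil$. Positions outside $[n]$ hold no points. Each position lies in $O(\ln n)$ columns. For every interval $I\subseteq[n]$, fix a column $\col I\supseteq I$ for which $2^h$ is the least power of two that is at least $|I|$. Then $|\col I|<4|I|$. We write $\col B$ for $\col I(B)$, and $B\cap X$ for the part of $B$ over a column $X$. A \emph{density} is a power of two in $[1/(4n),1]$.

\paragraph{Parameters.}
We assume that $n$ is large, and set
\[
\omega=\lceil\ln^{10}n\rceil,\qquad \eta=1/\omega,\qquad g=\lceil10\ln\omega\rceil=\Theta(\ell),\qquad \gamma=\eta^42^{-g}.
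\]
The algorithm has integer parameters $M\ge\omega^{10}$, $t\ge1$ and $d\le\ln^3n$. We put $K=M^t$ and $\kappa=(\ln M)/g\ge1/2$, and assume $K\le n$. The symbol $\eps$ stands for a quantity that is $O(\eta\ln^4n)$, not always the same one. High probability means probability $1-O(n^{-10})$.

\section{Technical overview}\label{sec:overview}

\subsection{The algorithm}

Choose a point of a box as a pivot, and recurse on the two halves. Every way of doing this produces a chain. For a \emph{fixed} randomized rule for choosing pivots, which we call a policy, the expected result is a sum over positions. It can therefore be estimated by sampling, with no maximum over exponentially many chains.

We start with uniform pivots. In each round we multiply the probability of each move by its estimated value. After $t$ rounds, the logarithm of the approximation factor is at most $1/t$ times the relative entropy between a good strategy and the initial policy.

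A good strategy picks a short random window of an optimal chain, and then a random point in the bounding box of that window. This differs much from a uniform pivot only if the window boxes have few points per chain element, compared with the whole box. In that case the potential $\psi$ falls during the next $g$ steps. Since $\psi$ starts at no more than $2L$, the total relative entropy is $O(\ell L)$. Hence $t\approx\ell L/\ln\alpha$ rounds suffice.

The sampling rate needed in a box depends on the local density of the optimal chain, which is unknown. We therefore cut the game into $d$ stages, in each of which the density changes by at most $M^{O(1)}$. Up to powers of $\ell$, we need $d\approx L/\ln M$. Passing to the next stage costs a factor $(\ln n)^{O(1)}$, and consulting the previous round costs a factor $M^{O(1)}$. The overhead is thus $\exp(O(d\ell+t\ln M))$. Balancing the two terms gives the square root in Theorem~\ref{thm:main}.

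\subsection{The lower bound}

LIS can simulate a read-once formula with max and sum gates. Each level of our formula is a table with one full row and sparse noise in the other rows. A single nonzero observation says little, since it is probably noise. To learn more, an algorithm must see two of them, and so must sample the table at a high enough rate. A much higher rate wastes queries.

The right rate is chosen at random on each of $h$ levels, and the algorithm must guess it on most of them. This costs a factor $2^h$. The size of the formula and the gap between its two possible values are both roughly $\exp(h^2)$. We take $h\approx\sqrt{\ln\alpha}$ and substitute the formula into itself about $L/h^2$ times, which gives overhead about $\exp(L/h)$.

An adaptive algorithm could learn the rates. To prevent it from using them, we interleave many independent formulas so that they must all be sampled at the same rates.

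\section{Main Algorithm for Estimating LIS}\label{sec:main}

In Section~\ref{sec:round} we use samples to define a family of nonempty \emph{canonical boxes}. Each carries a density $\rho(B)$, and the same box may occur with several densities. Every box consisting of a single point is canonical with density $1$. A piece $(B,C)$ is \emph{canonical} if $B$ is canonical and
\[
\rho(B)w(B)\le|C|\le4\rho(B)w(B).
\]

\begin{lemma}[Rounding; Section~\ref{sec:round}]\label{lem:round}
With high probability, for every piece $(B,C)$ there are a canonical piece $(B',C')$, with $B'\subseteq B$ and $C'\subseteq C$, and an integer $f\ge0$ such that
\[
|C'|\ge(1-4\eta)\eta^f|C|,\qquad \psi(B',C')+\tfrac f2\ln K\le\psi(B,C)+10\eta.
\]
\end{lemma}

Each canonical box $B$ has an estimate $V^i_j(B)\ge1$ for every depth $0\le i\le d$ and round $0\le j<t$. We set $V^0_j=1$ and define the other estimates in Section~\ref{sec:game}. They are defined for all canonical boxes, but computed only where needed.

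For any box $B$ and threshold $\theta>0$, let
\begin{equation}\label{eq:F}
F^i_j(B,\theta)=\max\sum_{B'}V^{\,i-b(B')}_j(B').
\end{equation}
The maximum is over increasing families of canonical boxes $B'\subseteq B$, each with an integer $b(B')\in[1,i]$ such that $\rho(B')w(B')\ge\gamma^{b(B')}\theta$. The empty family is allowed. Let $B_{\rm all}$ be the box containing the whole input.

\begin{lemma}[Upper bound and running time; Section~\ref{sec:game}]\label{lem:alg}
With high probability, $V^i_j(B)\le(1+4\eta)^i\,\LIS(B)$ for all $B,i,j$. Moreover, the numbers $F^d_j(B_{\rm all},\lambda n)$, $0\le j<t$, can be computed non-adaptively in time $\lambda^{-1}(\ln n)^{O(d)}K^{O(1)}$.
\end{lemma}

For the analysis, put $V^i_j=n^{-3}$ when $i<0$. Define the loss of a canonical piece by
\[
\loss_i(B,C)=\frac1t\sum_{j<t}\ln\frac{|C|}{V^i_j(B)}.
\]
It lies in $[-\ln(2n),4\ln n]$, and it is at most $0$ if $|C|=1$ and $i\ge0$.

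\begin{lemma}[Progress; Section~\ref{sec:progress}]\label{lem:progress}
There is a constant $c>0$ such that the following holds with high probability. For every canonical piece $(B,C)$ with $|C|>1$, there are a random canonical piece $(B^*,C^*)$ and a random integer $f\ge0$ that satisfy, with $\psi^+=\psi(B^*,C^*)+\frac f2\ln K$:
\begin{enumerate}
\item[(a)] $\E\,e^{\psi^+/2}\le(1+\eps)\,e^{\psi(B,C)/2}$;
\item[(b)] $\E\big[\psi^++\kappa\one_{|C^*|>1}\big]\le\psi(B,C)+\kappa-c\kappa$;
\item[(c)] $\loss_i(B,C)\le\E\big[\loss_{i-1-f}(B^*,C^*)+f\ln\omega\big]+\frac{2\ln M}{t}+\eps$ for all $1\le i\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a large constant $c_0$, set
\[
M=\omega^{10\lceil\sqrt{\ln\alpha}\,\rceil},\qquad
t=\left\lceil\frac{c_0\,\ell L}{\ln\alpha}\right\rceil,\qquad
d=\left\lceil\frac{c_0\,\ell(L+\ell)}{\kappa}\right\rceil.
\]
Then $\kappa=\Theta(\sqrt{\ln\alpha})=O(L)$, and both $d\ell$ and $\ln K$ are $O((L+\ell)\ell^2/\sqrt{\ln\alpha})$. If $K>n$, we can afford to compute $\LIS$ exactly. Otherwise we output
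\[
(1+4\eta)^{-d}\max_jF^d_j(B_{\rm all},\lambda n).
\]
By Lemma~\ref{lem:alg}, this takes the claimed time and the output is at most $\LIS$.

Suppose that $\LIS\ge\lambda n$. An optimal chain in $B_{\rm all}$ is a piece with $\psi\le2L$. Round it to a canonical piece $(B^0,C^0)$, with integer $f_0$. Apply Lemma~\ref{lem:progress} repeatedly to obtain pieces $(B^s,C^s)$ and integers $f_s$, up to the first index $N$ with $|C^N|=1$. Since $\psi\ge0$, part (b) gives
\[
\E N=O(L/\kappa),\qquad \E\sum_sf_s=O(L/\ln K).
\]

We next show that depth $d$ suffices. By part (a) and the maximal inequality for nonnegative supermartingales, except with probability $2\eta$,
\begin{equation}\label{eq:stay}
\psi(B^s,C^s)+\tfrac12(f_0+\dots+f_s)\ln K\le2L+1+2\ln\omega
\qquad\text{for all }s\le\min\{N,d\}.
\end{equation}
From any piece obeying this bound, part (b) shows that the expected number of remaining steps is at most some integer $N_1=O((L+\ell)/\kappa)$. The process then ends within $2N_1$ further steps with probability at least $1/2$. Repeat this argument $\lceil\log_2\omega\rceil$ times, and use \eqref{eq:stay} to bound $\sum_sf_s$. We get $\sum_{s\le N}(1+f_s)<d$ except with probability $3\eta$.

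The box $B^0$ may be used in $F^d_j(B_{\rm all},\lambda n)$ with $b=1+f_0$, because $\rho(B^0)w(B^0)\ge\eta^{f_0}\lambda n/8$. Iterate part (c) until the chain is a single point or the depth is used up. This gives
\[
\frac1t\sum_j\ln\frac{\LIS}{F^d_j(B_{\rm all},\lambda n)}
\le\Big(\frac{2\ln M}t+\eps\Big)\E N+\ln\omega\cdot\E\sum_sf_s+O(\eta\ln n)
=O\Big(\frac{\ell L}t\Big)+o(1).
\]
For large $c_0$ this is at most $\frac12\ln\alpha$. Since $(1+4\eta)^d=1+o(1)$, the output is at least $\LIS/\alpha$.
\end{proof}

\section{Canonical Boxes: Proof of Lemma~\ref{lem:round}}\label{sec:round}

For each column $X$ and density $\rho$, let $S(X,\rho)$ contain each position of $X$ independently with probability $q=\min\{1,\omega^4/(\rho|X|)\}$. Boxes cut out only polynomially many point sets. So by Chernoff bounds, with high probability, $|S(X,\rho)|\le2\omega^4/\rho$ and every box $B$ over $X$ satisfies
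\begin{equation}\label{eq:sample}
m(B)\ge\eta^2\rho|X|\quad\Longrightarrow\quad B\text{ has between }qm(B)/2\text{ and }2qm(B)\text{ sampled points}.
\end{equation}

An integer interval is \emph{round} if it has the form $(a2^h,b2^h]$ with $h\ge0$ and $1\le b-a\le K$. Any interval of $s$ integers can be made round by deleting at most $2s/K$ integers at each end: take the least $h\ge0$ with $2^h\ge s/K$. Each integer lies in $O(K^2\ln n)$ round subintervals of $[n]$.

\begin{definition}[Canonical boxes]
Let $I\subseteq[n]$ be round and let $\rho$ be a density. Sort the points at the positions $S(\col I,\rho)\cap I$ by value, take a round interval of ranks, and let $J$ be the closed interval spanned by the corresponding values. Then $I\times J$ is a canonical box of density $\rho$.
\end{definition}

For fixed $X$ and $\rho$, there are at most $K^{O(1)}/\rho$ canonical boxes with column $X$ and density $\rho$. Each value belongs to the value intervals of at most $K^{O(1)}$ of them.

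\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $B=I\times J$ and $k=|C|$. Trim $I$ to a round interval $I'$. If either deleted strip of $B$ contains at least $\eta k$ points of $C$, restart with that strip and those points. The width has shrunk by a factor of at least $K/2$.

Otherwise $I'\times J$ contains at least $k/2$ points of $C$. Choose the density $\rho$ with $\rho|I'|\in(k/4,k/2]$. Then \eqref{eq:sample} applies to every box over $I'$ of mass at least $\eta k$. The sampled points in $I'\times J$ form a nonempty interval of ranks. Trim it to a round interval, obtaining a canonical box $B'=I'\times J'$.

The parts of $I'\times J$ above and below $B'$ each contain at most $4qm(B)/K$ sampled points. If either contains at least $\eta k$ points of $C$, then its mass is at most $8m(B)/K$ by \eqref{eq:sample}, and we restart with it. Otherwise $C'=C\cap B'$ has at least $(1-4\eta)k$ points. Then $(B',C')$ is canonical, and $\psi$ has grown by at most $10\eta$.

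A restart keeps at least an $\eta$ fraction of the chain and lowers $\psi$ by at least $\ln(K/8)-2\ln\omega\ge\frac12\ln K$. As $\psi\ge0$, the procedure ends. Let $f$ be the number of restarts.
\end{proof}

\section{Algorithm for a Canonical Box: Proof of Lemma~\ref{lem:alg}}\label{sec:game}

\subsection{Algorithm Description}

Fix a canonical box $B_0$ with density $\rho$ and width $w_0$, and a depth $i\ge1$. We use the following lists of independent uniform positions in each column $X$. They are shared by all boxes $B_0$.
\[
\begin{array}{l|ccc}
\text{list}&\Pi(X,\rho)&Y(X,\rho,a,i,j)&Y'(X,\rho,i,j)\\ \hline
\text{length}&M^5/\rho&2^a\omega^4&M^{10}
\end{array}
\]

\subsubsection{The pivot game}

The \emph{pool} $Z(X)$ consists of the first $M^4$ entries of $\Pi(X,\rho)$ whose points lie in $B_0$, or of all such entries if there are fewer. The game starts at $B_0$. At a box $B$ there are two kinds of moves.
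\begin{itemize}
\item \emph{Pivot.} Choose an entry of $Z(\col B)$ that lies in $B$, and continue independently in both halves. Halves of width zero are discarded.
\item \emph{Stop.} Choose an integer $a\ge0$ with $2^a\le\min\{M^3,1/\rho\}$. This creates the \emph{exit} $e=(B,a)$. Its payoff in round $j$ is $F_j(e)=F^i_j(B,2^a\rho w(B))$.
\end{itemize}
The number $2^a\rho$ is a guess for the density of the chain in $B$. The exits of any play form an increasing family.

A \emph{policy} $\pi$ gives a distribution $\pi(\cdot\mid B)$ on the moves at each box. We write $\pi(e)$ for the probability that $e$ is among the exits. The initial policy $\pi_0$ makes a uniformly random stop with probability $\eta$, and otherwise takes a uniformly random pivot. It always stops if there is no pivot. Given $\pi_j$, round $j$ produces $V_j=V^i_j(B_0)$ and then $\pi_{j+1}$.

\subsubsection{Estimator computation}

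Spread the payoff of each exit evenly over the positions that it covers. For each label $a$, position $z$ and number $x>0$, define
\[
h_a(z)=\sum_{e=(B,a):\,z\in I(B)}\big(\pi_j(e)+\eta\pi_0(e)\big)\frac{F_j(e)}{w(B)},
\qquad
G(x)=\sum_a\sum_z\min\Big\{h_a(z),\frac{2^a\omega x}{w_0}\Big\}.
\]
Let $\widehat G(x)$ be the unbiased estimate of $G(x)$ in which the sum over $z$ for label $a$ is estimated from the list $Y(\col B_0,\rho,a,i,j)$. Define $V_j$ as the largest power $x\in[1,4n]$ of $1+\eta$ with $\widehat G(x)\ge x$. If there is none, set $V_j=1$.

\subsubsection{Updating the policy}

Call $(a,z)$ \emph{overloaded} if $h_a(z)>2^a\omega V_j/w_0$. The \emph{clipped payoff} of $e=(B,a)$ is
\[
r_j(e)=\sum_{\substack{z\in I(B)\\(a,z)\text{ not overloaded}}}\min\Big\{\frac{F_j(e)}{w(B)},\frac{M^9V_j}{w_0}\Big\}.
\]
For a move $\mu$ at $B$, let
\[
Q_j(B,\mu)=\frac{\eta V_jw(B)}{w_0}+\E\Big[\sum_{\text{exits }e}r_j(e)\Big],
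\qquad
R_j(B)=\sum_\mu\pi_j(\mu\mid B)\,Q_j(B,\mu),
\]
where the play starts with $\mu$ at $B$ and then follows $\pi_j$. The expectation is a sum over $z\in I(B)$ of terms in $[0,M^9V_j/w_0]$. Estimate this sum from $Y'(\col B,\rho,i,j)$ to obtain $\widehat Q_j(B,\mu)>0$, and set
\[
\pi_{j+1}(\mu\mid B)\ \propto\ \pi_j(\mu\mid B)\,\widehat Q_j(B,\mu).
\]

\subsection{Analysis}

\subsubsection{Concentration}

Each list is independent of the quantity that it estimates. One sample contributes at most $4\eta^3x$ to $\widehat G(x)$, and at most $(4\omega/M)Q_j(B,\mu)$ to $\widehat Q_j(B,\mu)$. There are polynomially many estimates. By Chernoff bounds, with high probability all of them satisfy
\begin{equation}\label{eq:conc}
|\widehat G(x)-G(x)|\le\eta\,(G(x)+x),\qquad \widehat Q_j=(1\pm\eta)Q_j.
\end{equation}
Chernoff bounds also give the following, with high probability.
\begin{itemize}
\item[(Z)] If $m(B_0\cap X)\ge\rho|X|/(4\omega)$, then $|Z(X)|=M^4$. Moreover, every box $B\subseteq B_0\cap X$ with $m(B)\ge m(B_0\cap X)/M^3$ contains $(1\pm\eta)M^4m(B)/m(B_0\cap X)$ entries of $Z(X)$.
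\end{itemize}
We assume these events from now on.

\subsubsection{Upper bound}

We use induction on $i$. The payoffs of any play sum to at most $(1+4\eta)^{i-1}\LIS(B_0)$. Hence $G(x)\le(1+\eta)(1+4\eta)^{i-1}\LIS(B_0)$ for all $x$. By \eqref{eq:conc}, and because $B_0$ is nonempty, $V_j\le(1+4\eta)^i\LIS(B_0)\le2n$.

We record two consequences for later use. The number $(1+\eta)V_j$ was tested and rejected, so $G(V_j)\le G((1+\eta)V_j)\le(1+4\eta)V_j$. Considering the non-overloaded and the overloaded terms of $G(V_j)$ in turn, we get
\begin{equation}\label{eq:root}
R_j(B_0)\le(1+5\eta)V_j,\qquad \sum_{(a,z)\text{ overloaded}}2^a\le2\eta w_0.
\end{equation}

\subsubsection{Runtime complexity}

All canonical boxes $B_0$ with the same column $X$ and density $\rho$ are processed together, by the following procedures.
\begin{itemize}
\item $\textsc{Sub}(X,\theta,i,j)$ calls $\textsc{Value}(X',\rho',i-b,j)$ for all $b\in[1,i]$, all columns $X'$ that meet $X$ and have $|X'|\le|X|$, and all $\rho'$ with $\rho'|X'|\ge\gamma^b\theta$. This supplies every term of $F^i_j(B,\theta')$ when $\col B=X$ and $\theta'\ge\theta$.
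\item $\textsc{Pay}(z,\rho,a,i,j)$ calls $\textsc{Sub}(X',2^a\rho|X'|/4,i,j)$ for all columns $X'\ni z$. This supplies the payoffs of all exits with label $a$ that cover $z$.
\item $\textsc{Value}(X,\rho,i,j)$ computes all $V^i_j(B_0)$. It reads $S(X,\rho)$. If $i>0$, then for each $a$ and each $z\in Y(X,\rho,a,i,j)$ it calls $\textsc{Policy}(X,z,\rho,i,j)$ and $\textsc{Pay}(z,\rho,a,i,j)$.
\item $\textsc{Policy}(X,z,\rho,i,j)$ computes, for each $B_0$, the policy $\pi_j$ at the boxes that cover $z$. It reads $S(X,\rho)$, and $\Pi(X',\rho)$ for all columns $X'\ni z$. If $j>0$, it calls $\textsc{Value}(X,\rho,i,j-1)$ and $\textsc{Policy}(X,z,\rho,i,j-1)$. Then, for each $X'\ni z$ and $z'\in Y'(X',\rho,i,j-1)$, it calls $\textsc{Policy}(X,z',\rho,i,j-1)$, and $\textsc{Pay}(z',\rho,a,i,j-1)$ for all $a$.
\end{itemize}
The main algorithm calls $\textsc{Sub}(\col[n],\lambda n,d,j)$ for each $j<t$. The calls and the positions read depend only on the random samples of positions, so the algorithm is non-adaptive.

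Give weight $1/\rho$ to a \textsc{Value} or \textsc{Policy} call with density $\rho$. Let $A(i,j)/\rho$ and $P(i,j)/\rho$ bound the total weights of their respective recursion trees, and put $\bar A(i,j)=\sum_{b=1}^i\gamma^{-b}A(i-b,j)$.

In \textsc{Sub}, there are $O(|X|/|X'|)$ columns of each size, and the admissible densities satisfy $\sum1/\rho'\le2|X'|/(\gamma^b\theta)$. So \textsc{Sub} has total weight $O(\ln n)\bar A(i,j)|X|/\theta$, and \textsc{Pay} has total weight $O(\ln^2n)\bar A(i,j)/(2^a\rho)$. In \textsc{Value}, the factor $2^{-a}$ cancels the factor $2^a$ in the length of $Y$. Therefore $P(i,0)=1$ and
\begin{align*}
A(i,j)&\le1+M^4P(i,j)+\omega^5\bar A(i,j),\\
P(i,j)&\le1+M^{11}\big(P(i,j-1)+A(i,j-1)+\bar A(i,j-1)\big).
\end{align*}
With $H=8\omega^5/\gamma=(\ln n)^{O(1)}$, induction gives $A(i,j)\le H^iM^{20j+5}$ and $P(i,j)\le H^iM^{20j}$. The total weight is thus $\lambda^{-1}(\ln n)^{O(d)}K^{O(1)}$.

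It remains to implement each call in time $K^{O(1)}$ times the sum of its weight and the weights of the calls whose results it uses. Sort the points read and the boxes returned by value, using the lowest value of each box. Distribute them to the boxes $B_0$ whose value intervals contain them. Each item goes to at most $K^{O(1)}$ boxes.

Now fix $B_0$ and $z$. A box of the game that covers $z$ has its two corners among those of $B_0$ and the pools of the columns containing $z$. There are $M^{O(1)}$ such boxes, and all probabilities and expectations at $z$ follow by dynamic programming over them. Each payoff \eqref{eq:F} is the maximum weight of an increasing family of boxes. A sweep with a prefix-maximum structure finds it in time near-linear in the number of boxes given to $B_0$.

All arithmetic consists of sums, products, quotients and comparisons of nonnegative numbers, so floating-point numbers with $O(\log n)$ bits suffice. This proves Lemma~\ref{lem:alg}.\qed

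\section{Analysis of the Pivot Game: Proof of Lemma~\ref{lem:progress}}\label{sec:progress}

Fix samples that satisfy the events of Sections~\ref{sec:round} and~\ref{sec:game}. All randomness in this section belongs to the analysis. Fix a canonical piece $(B_0,C)$ with density $\rho$, and write $k(B)=|C\cap B|$.

\subsection{A random path through the chain}

We \emph{split} a box $B$ with $k(B)\ge\omega$ as follows. Cut $C\cap B$ into $\omega$ consecutive \emph{windows} whose sizes differ by at most one. Each has between $\eta k(B)/2$ and $2\eta k(B)$ points. Let $[W]$ be the bounding box of a window $W$, and let $u(W)$ and $v(W)$ refer to the piece $([W],W)$.

Choose $W$ with probability $|W|/k(B)$. Choose a pivot uniformly among the entries of $Z(\col B)$ in $[W]$, or take any point of $W$ if there is no such entry. The children of $B$ are the halves that meet $C$. Only points of $W$ can be lost from the chain. A box with $k(B)<\omega$ is its own only child.

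Splitting repeatedly and independently gives a random tree rooted at $B_0$. Walk down it, choosing each child $B$ with probability proportional to $k(B)$. Let $B_s$ be the box after $s$ steps, let $W_s$ be the window chosen at $B_s$, and let $k_s,u_s,v_s,\psi_s$ refer to the piece $(B_s,C\cap B_s)$. Let $\mathcal F_s$ be the history of the walk up to $B_s$, before $W_s$ is chosen. Put $D=\lceil10\ln n\rceil$. We will only use the first $D+g$ steps, and the following properties.

\begin{itemize}
\item[(P1)] Given the tree, the walk from $B$ reaches a descendant $B'$ that is $s$ generations below with probability $(1+O(s\eta))\,k(B')/k(B)$.
\item[(P2)] Both $(1-2\eta)^se^{u_s}$ and $(1-2\eta)^se^{v_s}$ are supermartingales, because the two halves cover disjoint positions. By Jensen's inequality, $\E u_{\tau'}\le\E u_\tau+O(D\eta)$ for stopping times $\tau\le\tau'\le D+g$, and likewise for $v$.
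\item[(P3)] When $B$ is split, the larger of the children's counts has expectation at most $(3/4+O(\eta))k(B)\le\frac45k(B)$.
\end{itemize}

The first claim says that after $g$ steps the walk has caught up with the windows.

\begin{claim}\label{cl:window}
If $k_s>\omega^3$, then $\E[u_{s+g}-u(W_s)\mid\mathcal F_s]\le O(g\eta\ln n)$. The same holds for $v$.
\end{claim}

\begin{proof}
The descendants of $B_s$ after $g$ generations form an increasing family. Let $x$ be a uniform point of $C\cap B_s$, independent of the tree. Its window $W(x)$ has the same law as $W_s$. Let $\mathcal G$ be the event that $x$ lies in a descendant $B'\subseteq[W(x)]$. This event holds unless $x$ or an endpoint of $W(x)$ is lost, or $x$ shares its descendant with such an endpoint.

A fixed point is lost with probability at most $2g\eta$. By (P3), the descendant containing a fixed point has expected count at most $(4/5)^gk_s+\omega$. There are at most $2\omega$ endpoints of windows, so
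\[
\Pr[\neg\mathcal G]\le6g\eta+2\omega\big((4/5)^g+\omega/k_s\big)=O(g\eta).
\]
On $\mathcal G$, let $y=u(B',C\cap B')-u(W(x))$. The descendants inside $[W]$ have total mass at most $m([W])$, which gives $\E[\one_{\mathcal G}e^y]\le1$. Since $y\le e^y-1$, we get $\E[\one_{\mathcal G}\,y]\le\Pr[\neg\mathcal G]$. The claim follows from (P1) and $0\le u\le\ln n$. For $v$, use widths in place of masses.
\end{proof}

Put $\xi_s=u_s-u(W_s)$. The window boxes are disjoint, so $\E[e^{-\xi_s}\mid\mathcal F_s]\le1$. Let $T$ be the first $s$ at which one of the following holds.
\begin{itemize}
\item[(T1)] $k_s\le\omega^3$.
\item[(T2)] $s=D$; or $v_s>v_0+\ln\omega$; or $m(B_0\cap\col B_s)>\omega e^{u_0}k_s$; or $s>0$ and $W_{s-1}$ was a first or last window.
\item[(T3)] Some window $W$ equal or adjacent to $W_s$ has $u(W)<u_0-2\ln M$ or $v(W)<v_0-2\ln M$.
\item[(T4)] $\xi_0+\dots+\xi_s>\ln M$.
\end{itemize}

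\begin{claim}\label{cl:rare}
Condition (T2) holds at time $T$ with probability $O(\eta\ln^2n)$.
\end{claim}

\begin{proof}
By (P3), $\Pr[T=D]\le n(4/5)^{D-1}\le\eta$. For each fixed $s$, the second and fourth events have probability $O(\eta)$, by (P2) and by the sizes of the windows respectively.

For the third event, note that the boxes of one generation cover disjoint positions. So each column equals $\col B$ for at most four of them. As each position lies in $O(\ln n)$ columns, (P1) gives
\[
\E\big[m(B_0\cap\col B_s)/k_s\big]=O(\ln n)\,m(B_0)/k_0=O(\ln n)\,e^{u_0}.
\]
Apply Markov's inequality and sum over $s\le D$.
\end{proof}

We now define the random piece in the lemma. If (T1) holds at $T$, let $(B^*,C^*)$ consist of one uniformly random point of $C\cap B_T$, and let $f=0$. Otherwise obtain $(B^*,C^*)$ and $f$ by applying Lemma~\ref{lem:round} to $(B_{T+g},C\cap B_{T+g})$. In both cases $\psi^+\le\psi_{T+g}+10\eta$.

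\subsection{The potential: parts (a) and (b)}

Although $T$ depends on $W_T$, the time $T+g$ is a stopping time for $(\mathcal F_s)$. Part (a) follows from (P2) and the Cauchy--Schwarz inequality.

For part (b), let $\delta=\psi_0-\E\psi_{T+g}$. By (P2), each of $u_0-\E u_{T+g}$ and $v_0-\E v_{T+g}$ lies in $[-\eps,\delta+\eps]$. Call $s$ \emph{active} if $s\le T$ and $k_s>\omega^3$. This is determined by $\mathcal F_s$. The active steps are $0,\dots,T'-1$ for a stopping time $T'\in\{T,T+1\}$. Claim~\ref{cl:window}, telescoping and (P2) give
\begin{equation}\label{eq:entropy}
\E\sum_{s<T'}\xi_s\le\E\sum_{s<T'}(u_s-u_{s+g})+\eps
=\sum_{r<g}\E[u_r-u_{T'+r}]+\eps\le g\delta+1.
\end{equation}
The same bound holds with $v$ in place of $u$.

Let $p$ be the probability that neither (T1) nor (T2) holds at $T$. In that case, one of the three events below occurs, or the analogue for $v$ of one of the last two. We bound their probabilities. For the first two we use the inequality $\Pr[Y>\ln M]\ln M\le\E Y+\E e^{-Y}$, valid for any bounded $Y$.
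\begin{enumerate}
\item \emph{The sum $Y=\sum_{s<T'}\xi_s$ exceeds $\ln M$.} Here $\E e^{-Y}\le1$, so the probability is at most $(g\delta+2)/\ln M$.
\item \emph{$u_T<u_0-\ln M$.} Let $\tau$ be the first $s$ with $u_s<u_0-\ln M$, or $T+g$ if that is earlier. Take $Y=u_0-u_\tau$. By (P2), the probability is at most $(\delta+3)/\ln M$.
\item \emph{At some active step, a window $W$ equal or adjacent to $W_s$ has $u(W)<u_s-\ln M$.} Window sizes differ by a factor of at most two. So given $\mathcal F_s$, this has probability at most $5\Pr[\xi_s>\ln M\mid\mathcal F_s]$. Since $x+e^{-x}-1\ge0$ for all $x$,
\[
(\ln M-1)\Pr[\xi_s>\ln M\mid\mathcal F_s]\le\E[\xi_s+e^{-\xi_s}-1\mid\mathcal F_s]\le\E[\xi_s\mid\mathcal F_s].
\]
By \eqref{eq:entropy}, the total probability is at most $5(g\delta+1)/(\ln M-1)$.
\end{enumerate}
Hence $\delta\ge c_1p\kappa-O(1/g)$ for a constant $c_1\in(0,1)$. By Claim~\ref{cl:rare}, $\Pr[|C^*|>1]\le p+\eps$. So
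\[
\E\big[\psi^++\kappa\one_{|C^*|>1}\big]\le\psi_0-\delta+10\eta+\kappa(p+\eps)\le\psi_0+(1-c_1+o(1))\kappa,
\]
which is part (b).

\subsection{The loss: part (c)}

\paragraph{A strategy to compete with.}
We turn the walk into a sequence of moves $\mu_0,\dots,\mu_T$ of the pivot game. For $s<T$, the move $\mu_s$ is the chosen pivot. Since (T2) and (T3) fail at $s$, with $X=\col B_s$ we have
\[
m(B_0\cap X)\ge k_s\ge\frac{\rho|X|}{4\omega},\qquad
m([W_s])\ge\frac{e^{u_0}k_s}{2\omega M^2}\ge\frac{m(B_0\cap X)}{M^3}.
\]
So (Z) applies to both $[W_s]$ and $B_s$. In particular, the pivot comes from the pool and the move is legal.

The move $\mu_T$ is a stop, and we call its exit $e=(B_T,a)$. Say that the walk is \emph{regular} if (T2) fails at $T$. For an irregular walk, take $a=0$. For a regular walk, take the largest $a$ with $2^a\le\max\{1,k_T/(\rho w(B_T))\}$.

This label is legal. Clearly $2^a\rho\le1$. If $T=0$, then $2^a\le4$. If $T>0$, then $B_T$ contains a whole window $W$ adjacent to $W_{T-1}$. Since (T3) failed at $T-1$,
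\[
w(B_T)\ge|W|e^{v_0}/M^2\ge k_T/(8\omega M^2\rho),
\]
and so $2^a\le M^3$. For a regular walk, the threshold $\theta=2^a\rho w(B_T)$ also satisfies
\begin{equation}\label{eq:theta}
k_T/2\le\theta\le\omega k_T.
\end{equation}

Let $\sigma_s(\cdot)$ be the law of $\mu_s$ given the earlier moves and the halves chosen. These determine the earlier windows. By (Z), for $s<T$,
\[
\frac{\sigma_s(\mu_s)}{\pi_0(\mu_s\mid B_s)}
\le(1+O(\eta))\,\frac{|W_s|}{k_s}\cdot\frac{m(B_s)}{m([W_s])}=(1+O(\eta))\,e^{\xi_s}.
\]
For the stop, this ratio is $O(\omega\ln n)$. As (T4) does not hold before $T$, we always have
\begin{equation}\label{eq:ratio}
\prod_{s\le T}\frac{\sigma_s(\mu_s)}{\pi_0(\mu_s\mid B_s)}\le M^2.
\end{equation}

\paragraph{Regret.}
Fix $i\ge1$. The update rule and \eqref{eq:conc} give
\[
\ln\frac{k_s}{R_j(B_s)}\le\ln\frac{k_s}{Q_j(B_s,\mu_s)}+\ln\frac{\pi_{j+1}(\mu_s\mid B_s)}{\pi_j(\mu_s\mid B_s)}+3\eta.
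\]
For a pivot, $Q_j(B_s,\mu_s)$ is at least the sum of $R_j$ over the children. By concavity of the logarithm,
\[
\ln\frac{k_s}{Q_j(B_s,\mu_s)}\le\E\ln\frac{k_{s+1}}{R_j(B_{s+1})}+3\eta,
\]
where the expectation is over the choice of the child.

Sum these inequalities along the walk and over $j<t$. The policy terms telescope to $\E\sum_{s\le T}\ln\big(\pi_t(\mu_s\mid B_s)/\pi_0(\mu_s\mid B_s)\big)$. Relative entropy is nonnegative, so replacing $\pi_t(\cdot\mid B_s)$ by $\sigma_s$ can only increase this. By \eqref{eq:ratio}, it is then at most $2\ln M$. Together with \eqref{eq:root}, this gives
\begin{equation}\label{eq:regret}
\loss_i(B_0,C)\le\frac1t\sum_j\E\ln\frac{k_T}{Q_j(B_T,\mu_T)}+\frac{2\ln M}t+\eps.
\end{equation}

\paragraph{Clipping.}
Fix $j$, and choose $z$ uniformly in $I(B_T)$. Consider one regular sequence $\tau$ of moves and halves, with final label $a$. Let $\sigma(\tau)$ be the product of its move probabilities $\sigma_s(\mu_s)$. By (P1) and \eqref{eq:theta}, the pair $(\tau,z)$ has probability at most
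\[
\sigma(\tau)\cdot\frac{2k_T}{k_0\,w(B_T)}\le\sigma(\tau)\cdot\frac{4\cdot2^a}{w_0}.
\]
A position $z$ determines the choice of halves. So the numbers $\sigma(\tau)$, over all $\tau$ whose exit covers $z$, sum to at most $1$. By \eqref{eq:root}, the walk is regular with $(a,z)$ overloaded with probability at most $8\eta$.

Call an exit $e'=(B,a)$ \emph{large} if $F_j(e')/w(B)>M^9V_j/w_0$. Suppose that $(a,z)$ is not overloaded. Because of the term $\eta\pi_0$ in $h_a(z)$, the large exits with label $a$ that cover $z$ have total $\pi_0$-probability at most $2^a\omega^2/M^9$. By \eqref{eq:ratio}, the probability that the walk is regular, $(a,z)$ is not overloaded and $e$ is large is at most
\[
\sum_a4\cdot2^a\cdot M^2\cdot\frac{2^a\omega^2}{M^9}\le\frac{8\omega^2}M\le\eta.
\]

Let $\phi$ be the fraction of positions of $B_T$ at which the payoff of $e$ is dropped or reduced. With Claim~\ref{cl:rare}, we have shown that $\E\phi=O(\eta\ln^2n)$. Now $Q_j(B_T,\mu_T)\ge n^{-2}+(1-\phi)F_j(e)$ and $F_j(e)\le2n$. Treating the cases $\phi\le1/2$ and $\phi>1/2$ separately,
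\begin{equation}\label{eq:clip}
\E\ln\frac{F_j(e)+n^{-2}}{Q_j(B_T,\mu_T)}\le O(\ln n)\,\E\phi\le\eps.
\end{equation}

\paragraph{The payoff.}
It remains to show that
\begin{equation}\label{eq:payoff}
\E\ln\frac{k_T}{F_j(e)+n^{-2}}\le\E\Big[\ln\frac{|C^*|}{V^{i-1-f}_j(B^*)}+f\ln\omega\Big]+\eps.
\end{equation}
Irregular walks contribute an error of at most $\eps$, by Claim~\ref{cl:rare}. So consider a regular walk.

If (T1) holds at $T$, then $\gamma\theta\le1$ by \eqref{eq:theta}. The one-point boxes of $C\cap B_T$ may therefore all be used in \eqref{eq:F} with $b=1$. The bound follows from concavity of the logarithm.

Otherwise, condition on the at most $2^g$ descendants $B'$ of $B_T$ after $g$ generations. Round each one to a canonical piece $(B'',C'')$, with integer $f'$. If $k(B')\ge\eta2^{-g}k_T$, then by \eqref{eq:theta},
\[
\rho(B'')w(B'')\ge\eta^{f'}k(B')/8\ge\gamma^{1+f'}\theta.
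\]
In this case put $x(B')=V^{i-1-f'}_j(B'')$. For the other descendants, which the walk reaches with total probability $O(\eta)$, put $x(B')=n^{-3}$.

Each $x(B')$ is either an admissible term of \eqref{eq:F} or equal to $n^{-3}$. The boxes form an increasing family, so $F_j(e)+n^{-2}\ge\sum_{B'}x(B')$. By concavity and (P1),
\[
\ln\frac{k_T}{F_j(e)+n^{-2}}\le\E\ln\frac{k_{T+g}}{x(B_{T+g})}+O(g\eta).
\]
Finally, $k_{T+g}\le\omega^f|C^*|/(1-4\eta)$ by Lemma~\ref{lem:round}. This proves \eqref{eq:payoff}. Combining \eqref{eq:regret}, \eqref{eq:clip} and \eqref{eq:payoff} gives part (c).\qed

\section{Lower Bound: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The notation of this section is independent of Sections~\ref{sec:prelim}--\ref{sec:progress}. For distributions $p,p'$, let
\[
H^2(p,p')=\sum_y\Big(\sqrt{p(y)}-\sqrt{p'(y)}\Big)^2,\qquad
\Delta(p,p')=\sum_y\frac{(p(y)-p'(y))^2}{p(y)+p'(y)}.
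\]
We use the following standard facts. The function $H$ is a metric, and $H^2$ is jointly convex and subadditive over products. Also $H^2\le\|p-p'\|_1$ and $H^2\le\Delta\le2H^2$, and the total variation distance is at most $\sqrt{\Delta/2}$.

A \emph{formula} is an ordered tree of $\MAX$ and $\SUM$ gates, with a separate Boolean input at each leaf. The leaves are numbered from left to right.

\begin{definition}[Hard pair]
A \emph{$(k,\theta,\chi)$-hard pair} consists of a random formula $\Phi$ and, for each $\Phi$, two distributions $\mu^1_\Phi,\mu^0_\Phi$ on its inputs, with the following properties.
\begin{enumerate}
\item $\Phi$ has $k^2$ leaves, and its value on the all-ones input is $k$.
\item Inputs from $\mu^1_\Phi$ have value $k$, and inputs from $\mu^0_\Phi$ have value at most $\theta k$.
\item For every fixed set $Q$ of leaves, $\E_\Phi\,\Delta(\mu^1_\Phi|_Q,\mu^0_\Phi|_Q)\le\chi|Q|/k$.
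\end{enumerate}
\end{definition}

\begin{lemma}[Basic pair]\label{lem:gadget}
There is a constant $P_0$ with the following property. Let $h$ be a sufficiently large integer, let $1\le R\le h/4$ be an integer, and put $P=\max\{P_0,\lceil R^{4R/h}\rceil\}$ and $k=h^{40Ph^2}$. Then there is a $(k,k^{-R/(4h)},2^{-h})$-hard pair.
\end{lemma}

\begin{lemma}[Substitution]\label{lem:product}
Given hard pairs with parameters $(k_1,\theta_1,\chi_1)$ and $(k_2,\theta_2,\chi_2)$, there is one with parameters $(k_1k_2,\theta_1+\theta_2,\chi_1\chi_2)$.
\end{lemma}

\begin{lemma}[Superposition]\label{lem:adaptive}
Suppose that there is a $(k,\theta,\chi)$-hard pair with $k$ sufficiently large, $\theta\ge1/k$, $\chi\le1$ and $2k^5\le\min\{1/\lambda,\lambda n\}$. Then distinguishing $\LIS\ge\lambda n$ from $\LIS\le5\theta\lambda n$ with probability $2/3$ takes $\Omega(1/(\chi\lambda))$ adaptive queries.
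\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} using Lemmas~\ref{lem:gadget}--\ref{lem:adaptive}]
For the first part, take $h=\lceil2\sqrt{\ln\beta}\rceil$ and $R=\lfloor h/\ln h\rfloor$. Then $P=O(1)$, and the basic pair has $\ln k=\Theta(h^2\ln h)$ and $\theta\le e^{-h^2}$. Let $s=\lfloor L_*/(6\ln k)\rfloor$. The bound on $\alpha$ ensures that $s\ge1$. Substitution gives a $(k^s,s\theta,2^{-hs})$-hard pair. Here $5s\theta<1/\alpha$ and $hs=\Omega(L_*/(h\ln h))$, so Lemma~\ref{lem:adaptive} gives the claim.

For the second part, take $R=\lceil100\delta h\rceil$. Then $P=O(h^{400\delta})$ and $\ln k=h^{2+O(\delta)}$. Choose the largest $h$ with $\ln k\le L_*/6$. For large $h$, increasing $h$ by one at most doubles $\ln k$, so $\ln k\ge L_*/12$. Thus $h\ge L_*^{1/2-O(\delta)}$ and $\theta\le e^{-2\delta L_*}<1/(5\alpha)$. Apply Lemma~\ref{lem:adaptive} to the basic pair.
\end{proof}

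\subsection{The basic pair: Proof of Lemma~\ref{lem:gadget}}

\paragraph{The formula.}
Put $U=h^{5h}$, $G=U^4$ and $W=G^P$, so that $k=W^{2h}$. A formula of level $0$ is a leaf. For level $s\ge1$, choose $b$ uniformly from $[P]$. From top to bottom, use six layers of gates with the following fan-ins:
\[
\SUM_{W/G^b},\quad\MAX_{G^b},\quad
\underbrace{\MAX_W}_{\text{table}},\quad
\underbrace{\SUM_W}_{\text{row}},\quad
\underbrace{\SUM_{G^b}}_{\text{slot}},\quad\MAX_{W/G^b}.
\]
Below them place independent formulas of level $s-1$. The subtrees rooted in the three marked layers are called tables, rows and slots. Their sets of leaves do not depend on $b$. A formula of level $s$ has $W^{4s}$ leaves, and its all-ones value is $W^{2s}$.

\paragraph{The inputs.}
A subtree is either \emph{dead}, meaning that all its inputs are zero, or \emph{live} with a type $r\in\{0,\dots,R\}$. A live leaf equals $1$ exactly when its type is $0$. Types propagate downward as follows, with independent choices throughout.
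\begin{itemize}
\item A table of type $r$ picks a uniformly random \emph{special row}, all of whose slots get type $r$. Each other slot independently draws a number $i\in\{0,\dots,R\}$, each with probability $P/W$, and gets type $\max\{i,r-1\}$. With the remaining probability it is dead. We call this \emph{$r$-noise}.
\item In the other four layers, a $\SUM$ gate passes its type to all its children. A $\MAX$ gate passes its type to one uniformly random child, and its other children are dead.
\end{itemize}
Let $\nu=1+(R+1)P\le h^2$. In a live formula of level $s$, a given leaf equals $1$ with probability at most $(\nu/W^2)^s$.

\paragraph{Values.}
Type $0$ always attains the all-ones value, through the special rows. Suppose that no non-special row has more than $\sqrt W$ live slots. Then, by induction, type $r$ attains at most a $W^{-r/2}$ fraction of the all-ones value. Indeed, a non-special row has at most a $W^{-1/2}$ fraction of live slots, each of type at least $r-1$. The assumption fails with probability at most
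\begin{equation}\label{eq:fail}
W^{4h}\big(e\nu/\sqrt W\big)^{\sqrt W}\le4^{-h}/k.
\end{equation}

\paragraph{Indistinguishability.}
Fix a query set $Q$ in a formula of level $s$. The \emph{view} of a subtree is its input restricted to $Q$. Fix the formula for now. For a slot $\sigma$ and $r\ge1$, let $d_r(\sigma)$ be the value of $H^2$ between its views under types $r$ and $r-1$. Put $d_0=0$. Also let
\[
z_\sigma=|Q\cap\sigma|\cdot\frac{G^b}W\Big(\frac\nu{W^2}\Big)^{s-1}.
\]
This bounds the probability that the slot, if live, has a nonzero view. For a row $\tau$, let $z_\tau=\sum_{\sigma\in\tau}z_\sigma$, and let $\bar z$ be the average of $z_\tau$ over the rows of its table. Call the row \emph{tuned} if $z_\tau$ or $\bar z$ lies in $[U^{-2},U]$. Both quantities are proportional to $G^b$, and $G>U^3$. So a row is tuned for at most two values of $b$.

\begin{claim}\label{cl:table}
The value of $H^2$ between the views of a table under types $r$ and $r-1$ is at most an absolute constant times
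\[
\frac{RP}W\sum_\sigma d_{r-1}(\sigma)+\frac1W\sum_{\sigma\text{ in a tuned row}}d_r(\sigma)+\frac1{PW}\sum_\sigma d_r(\sigma)+\frac{\bar z}U.
\]
\end{claim}

\begin{proof}
Consider the hybrid with a special row of type $r-1$ and with $r$-noise. It differs from type $r-1$ only in the noise slots with $i\le r-2$, whose type changes from $r-2$ to $r-1$. Convexity and subadditivity bound this change by the first term.

It remains to compare the hybrid with type $r$. They differ only in the special row. Given that $\tau$ is special, $H^2\le\min\{2,\sum_{\sigma\in\tau}d_r(\sigma)\}$. If $\bar z>U$, the last term suffices. If $\bar z\in[U^{-2},U]$, all rows are tuned and the second term suffices.

So assume that $\bar z<U^{-2}$, and use convexity over the choice of the special row. Rows with $z_\tau>U$ form at most a $\bar z/U$ fraction of all rows, and are covered by the last term. Rows with $z_\tau\in[1/U,U]$ are tuned. Call the remaining rows \emph{light}. They are at least half of the rows, and we now condition on the special row being light.

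Given the special row $\tau$, the slots are independent, and the expected number with a nonzero view is at most $z_\tau+\nu\bar z$. So under either distribution, the expected number of ordered pairs of distinct slots with nonzero views is at most
\begin{equation}\label{eq:pairs}
\E_\tau(z_\tau+\nu\bar z)^2\le4\bar z/U+2\nu^2\bar z^2=O(\bar z/U).
\end{equation}

For $y\ne0$, let $m_\sigma(y)$ and $m'_\sigma(y)$ be the probabilities that slot $\sigma$ has view $y$ under the two distributions. Each of $m,m'$ has total mass at most $(2+\nu)\bar z\le1/2$. Replace the first distribution by one that shows $y$ in $\sigma$, and zeros elsewhere, with probability $m_\sigma(y)$, and otherwise shows only zeros. Replace the second in the same way, using $m'$. By \eqref{eq:pairs}, each replacement moves the distribution by $O(\bar z/U)$ in $\ell_1$.

Let $p_r$ be the law of the view of $\sigma$ under type $r$. The slot lies in the special row with probability at most $2/W$, and $r$-noise contains both types $r$ and $r-1$. Hence
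\[
|m_\sigma(y)-m'_\sigma(y)|\le\frac2W|p_r(y)-p_{r-1}(y)|,\qquad
m_\sigma(y)\ge\frac P{2W}\big(p_r(y)+p_{r-1}(y)\big).
\]
So the nonzero outcomes contribute $O(1/(PW))\sum_\sigma d_r(\sigma)$ to $\Delta$. By Cauchy--Schwarz, the all-zero outcome contributes no more than they do. This gives the third term.
\end{proof}

For $r\ge1$, let $c_{s,r}$ be the least number such that, for every $Q$, the views of a level-$s$ formula under types $r$ and $r-1$ satisfy $\E_\Phi H^2\le c_{s,r}|Q|/W^{2s}$. Put $c_{s,0}=0$. Then $c_{0,1}=2$, and $c_{0,r}=0$ for $r>1$. By convexity and subadditivity,
\[
\E[d_r(\sigma)\mid b]\le\frac{G^b}W\cdot\frac{c_{s-1,r}\,|Q\cap\sigma|}{W^{2s-2}}.
\]
Similarly, $H^2$ for the whole formula is at most $G^{-b}$ times the sum of $H^2$ over its tables. The factors $G^b$ cancel, and each row is tuned with probability at most $2/P$. So Claim~\ref{cl:table} gives, for an absolute constant $A\ge1$,
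\[
c_{s,r}\le A\Big(RP\,c_{s-1,r-1}+\frac{c_{s-1,r}}P+\frac{\nu^h}U\Big).
\]

When we unroll this recurrence, the first term is taken fewer than $R$ times on any branch. We have $R^R\le P^{h/4}$, $2R-h\le-h/2$ and $RP\le h^2$. With $P_0=\lceil(8A)^4\rceil$ and $h$ large, it follows that
\[
c_{h,r}\le2(2A)^hR^RP^{2R-h}+hA(2ARP)^h\nu^h/U\le3\cdot4^{-h}.
\]
By the triangle inequality, types $0$ and $R$ at level $h$ satisfy $\E_\Phi H^2\le3R^24^{-h}|Q|/k$.

Let $\mu^1_\Phi$ be type $0$. Let $\mu^0_\Phi$ be type $R$, conditioned on no non-special row having more than $\sqrt W$ live slots. By \eqref{eq:fail}, every nonempty $Q$ has $\E_\Phi\Delta=O(R^24^{-h})|Q|/k\le2^{-h}|Q|/k$.\qed

\subsection{Substitution: Proof of Lemma~\ref{lem:product}}

Replace each leaf $x$ of the first formula by an independent copy $\Phi_x$ of the second. If the leaf had bit $X$, draw the input of $\Phi_x$ from $\mu^X_{\Phi_x}$. Formulas are monotone, positively homogeneous and subadditive. So the two values are $k_1k_2$ and at most $(\theta_1+\theta_2)k_1k_2$.

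Fix $Q$ and all the formulas. Let $S\in\{\pm1\}$ be uniform, and let it select one of the two distributions. Then
\[
\Delta=2\,\E\big[\E[S\mid\text{view}]^2\big].
\]
Let $w_0,w_1$ be the two laws of the view $Y$ of $\Phi_x$, and put $p_x=\min\{1,\Delta(w_0,w_1)\}$. Following \cite{PW20,AB20}, replace $Y$ by an observation that reveals $X$ with probability $p_x$, and otherwise reveals nothing. We check that this cannot decrease $\Delta$.

Condition on all other observations, and let $\pi=\Pr[X=1]$. Then
\[
\operatorname{Var}\E[X\mid Y]=\pi^2(1-\pi)^2\sum_y\frac{(w_1(y)-w_0(y))^2}{\pi w_1(y)+(1-\pi)w_0(y)}\le p_x\operatorname{Var}X.
\]
Now $\E[S\mid X]$ is affine in $X$, and $Y$ depends on $S$ only through $X$. So $\operatorname{Var}\E[S\mid Y]\le p_x\operatorname{Var}\E[S\mid X]$. The right side is exactly what the new observation gives.

After all the replacements, we see the input of the first formula on a random set $Q'$. This set is independent of that formula and its input, and $\E|Q'|=\sum_x\E p_x\le\chi_2|Q|/k_2$. The hardness of the first pair gives $\E\Delta\le\chi_1\chi_2|Q|/(k_1k_2)$.\qed

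\subsection{Superposition: Proof of Lemma~\ref{lem:adaptive}}

\paragraph{The sequence.}
Give the leaves of a formula distinct positive values, so that the children of a $\SUM$ gate occupy increasing ranges and those of a $\MAX$ gate occupy decreasing ranges. The LIS among the leaves set to $1$ is then the value of the formula.

Take $N=k^4$ independent formulas $\Phi_1,\dots,\Phi_N$, called \emph{copies}. In the NO case, all inputs come from $\mu^0$. In the YES case, one uniformly random copy uses $\mu^1$ instead.

The sequence consists of $N$ \emph{repetitions}. Each repetition has one block for each leaf $x\in[k^2]$, in order. A block has $N$ positions, assigned to the copies by an independent uniform bijection. Consider the position of copy $c$ in block $x$ of repetition $j$. It holds $0$ if bit $x$ of copy $c$ is zero. Otherwise it holds the triple $(c,j,\text{value of leaf }x\text{ in }\Phi_c)$. Triples are ordered lexicographically and lie above $0$.

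The length is $k^{10}$. In the YES case, the nonzero entries contain a chain of size $Nk=k^5$. Along any chain of nonzero entries, both $c$ and $j$ are nondecreasing, so the chain meets fewer than $2N$ pairs $(c,j)$. In the NO case it therefore has size at most $2\theta k^5$.

\paragraph{Simulating an adaptive algorithm.}
Let $q_0=k/(100\chi)$ and $q=\lfloor N(q_0-1)/2\rfloor$. We show that a deterministic algorithm with $q$ queries has advantage at most $1/5+o(1)$. This holds even if it is told all the formulas, and the copy at each queried position.

Draw independent uniform times $T_{c,x}\in[0,1]$. In each block, assign the positions to \emph{names} in $[N]$ by a uniform bijection. When the algorithm meets a name for the first time in the blocks of leaf $x$, bind that name, for leaf $x$, to the next unused copy in order of $T_{c,x}$. This samples a uniform permutation of the names lazily, so the sequence has the right law. The copies seen at leaf $x$ form a prefix of the time order.

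When the algorithm ends, let $r_x$ be the least nonnegative multiple of $k^{-2}$ that is at least all the times seen at $x$. Reveal to it the input of each copy $c$ on $Q_c=\{x:T_{c,x}\le r_x\}$, together with all times and names.

With probability $1-o(1)$, for every $x$ and every multiple $r\le1$ of $k^{-2}$, at least $rN/2$ copies have $T_{c,x}\le r$. All copies with $T_{c,x}\le r_x-k^{-2}$ were seen at $x$. Hence
\begin{equation}\label{eq:rates}
\sum_xr_x\le2q/N+1\le q_0.
\end{equation}

Let $\Lambda_c$ be the likelihood ratio of $\mu^1_{\Phi_c}$ to $\mu^0_{\Phi_c}$ on the revealed bits of copy $c$. The likelihood ratio of the whole transcript is $\frac1N\sum_c\Lambda_c$. So the advantage is at most
\[
\E_{\rm NO}\Big(1-\frac1N\sum_c\Lambda_c\Big)_+\le\E_{\rm NO}\,\frac1N\sum_c(1-\Lambda_c)_+.
\]

For a \emph{fixed} vector $(r_x)$ satisfying \eqref{eq:rates}, the terms $(1-\Lambda_c)_+\in[0,1]$ are independent. The mean of each is an expected total variation distance on a random set of expected size at most $q_0$, so it is at most $\sqrt{\chi q_0/(2k)}<1/10$. By Hoeffding's inequality, their average exceeds $1/5$ with probability at most $e^{-N/50}$. There are only $(k^2+1)^{k^2}=e^{o(N)}$ vectors. So with probability $1-o(1)$ the bound holds for all of them, including the one chosen by the algorithm. The advantage is at most $1/5+o(1)$.

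\paragraph{General $n$ and $\lambda$.}
Replace each nonzero entry by an increasing run of length $s=\lceil\lambda n/k^5\rceil$, and each zero by $s$ zeros. Concatenate $Z=\lfloor n/(sk^{10})\rfloor\ge1/(4\lambda k^5)$ independent such instances, with their nonzero values in decreasing ranges, and pad with zeros. Either all instances are NO, or one uniformly random instance is YES. In the first case $\LIS\le2\theta k^5s+1\le5\theta\lambda n$, and in the second $\LIS\ge\lambda n$.

Suppose that an algorithm distinguishes these cases with at most $Zq/100$ queries. Given a single instance, put it in a random place and simulate NO instances in the other places. Run the algorithm, but stop and answer YES if it tries to query the given instance more than $q$ times. In the NO case this happens with probability at most $1/100$. The resulting advantage is at least $1/3-1/100$, which contradicts the bound above. So $\Omega(Zq)=\Omega(1/(\chi\lambda))$ queries are needed.\qed

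\end{document}
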